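\documentclass[12pt,reqno]{amsart}

\usepackage{amsthm,amsmath,amsfonts,amssymb,mathtools,dsfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Eat}{\mathcal{E}^{\mathrm{at}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathds{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator*{\avg}{avg}

\numberwithin{equation}{section}

\begin{document}

\title[Excess charge and capacity]{Excess charge and capacity in reduced and full Hartree-Fock molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study molecules in Hartree-Fock theory, with or without the exchange term.
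We show that the excess charge is at most a universal constant times the Newtonian capacity of the union of the unit balls around the nuclei.
In particular, $K$ nuclei of total charge $Z$ bind at most $Z+CK$ electrons, whatever their charges and positions.
The capacity bound is optimal, up to a constant factor, for every shape of the molecule.
\end{abstract}

\maketitle

\section{Introduction}
Consider $N>0$ electrons with $q$ spin states in the field of fixed nuclei.
The nuclear charge is a finite measure $m\ge0$, $m\neq 0$, with compact support $S\subset\R^3$, and we put
\[
Z=m(\R^3),\qquad V=m\star|x|^{-1}.
\]
An ordinary molecule corresponds to $m=\sum_{j=1}^K z_j\delta_{R_j}$ with $z_j>0$.
The states of the electrons are the self-adjoint operators on $L^2(\R^3;\mathbb{C}^q)$ in the set
\[
\cP=\{\gamma\colon 0\le\gamma\le1,\ \tr[(1-\Delta)\gamma]<\infty\}.
\]
If $\gamma=\sum_i\lambda_i|\xi_i\rangle\langle\xi_i|$ is the spectral decomposition, the density is $\rho_\gamma=\sum_i\lambda_i|\xi_i|^2$.
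We write $|\gamma(x,y)|$ for the Hilbert-Schmidt norm of the $q\times q$ matrix $\gamma(x,y)$.
The energy of $\gamma$ is
\[
\E(\gamma)=\tr\left[\left(-\frac12\Delta-V\right)\gamma\right]+D[\rho_\gamma]-\alpha X(\gamma),
\]
where
\[
D[\rho]=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dxdy,\qquad
X(\gamma)=\frac12\iint\frac{|\gamma(x,y)|^2}{|x-y|}\,dxdy.
\]
The choice $\alpha=0$ gives the reduced Hartree-Fock (RHF) model, and $\alpha=1$ gives the Hartree-Fock (HF) model.
We treat both at once and set
\[
E(N)=\inf\{\E(\gamma)\colon\gamma\in\cP,\ \tr\gamma=N\}.
\]
For $\alpha=1$ and integer $N$, this is also the infimum over Slater determinants~\cite{Lieb1981}.

The ionization conjecture for molecules asks for a bound $N\le Z+CK$, with a universal $C$, whenever $E(N)$ has a minimizer (see~\cite{Lewin}).
Lieb~\cite{Lieb1984} proved $N<2Z+K$.
For atoms, Solovej proved the conjecture in RHF theory~\cite{SolovejRHF} and in HF theory~\cite{SolovejIC}.
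For RHF molecules, Goto~\cite{Goto} obtained $N\le Z+C_K$, assuming that the charges are comparable and that the minimal distance $R_\mathrm{min}$ between nuclei is bounded below.
She left open whether $C_K$ grows linearly.
Her later preprint~\cite{Goto2} states the bound $N\le Z+CK\min\{1,R_\mathrm{min}/4\}^{-3}$ for the HF and M\"uller models, which degenerates as two nuclei approach each other.
In other models, the bound $Z+CK$ is due to Benguria and Lieb~\cite{BL} for Thomas-Fermi-von Weizs\"acker theory, and to a recent preprint of OpenAI~\cite{OpenAI} for strictly bound states of the many-body Schr\"odinger operator with $z_j\ge1$.
See~\cite{FNV,ChenWu,Wu} for Thomas-Fermi-Dirac-von Weizs\"acker theory.

We prove the conjecture for RHF and HF molecules with no assumption on the nuclei.
We also show that the excess charge is governed by a quantity which can be much smaller than $K$.
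For a compact set $\Sigma\subset\R^3$ let $\Sigma_t=\{x\colon\dist(x,\Sigma)\le t\}$.
Let $\capa$ be the Newtonian capacity, normalized so that a ball of radius $t$ has capacity $t$.

\begin{theorem}[Maximal ionization]
\label{thm.main}
Let $\alpha\in\{0,1\}$.
There is a constant $C$, depending only on $q$, such that for every $m$, if $E(N)$ has a minimizer, then
\[
N\le Z+C\capa(S_1).
\]
In particular, for $K$ point nuclei with arbitrary charges and positions,
\[
N\le Z+C\min\{K,\,1+\diam S\}.
\]
\end{theorem}

\begin{theorem}[Optimality]
\label{thm.sharp}
Let $\alpha\in\{0,1\}$.
There is a constant $c>0$, depending only on $q$, with the following property.
Every nonempty compact set $\Sigma\subset\R^3$ contains points $R_1,\dots,R_K$ such that, for $m=\frac12\sum_{j=1}^K\delta_{R_j}$, the energy $E(N)$ has a minimizer for some
\[
N\ge Z+c\capa(\Sigma_1).
\]
If $\alpha=1$, then $N$ can be taken to be an integer and the minimizer to be a projection.
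\end{theorem}

\begin{remark}
Together, the theorems say that the largest excess charge which nuclei placed in $\Sigma$ can bind is comparable to $\capa(\Sigma_1)$, uniformly in $\Sigma$.
For $K$ points far apart this capacity is close to $K$, so the linear bound cannot be improved in general.
On the other hand, a piece of a crystal with $K$ nuclei and diameter $O(K^{1/3})$ binds only $O(K^{1/3})$ extra electrons.
We do not determine the best value of $C$; in particular, we do not obtain the expected bound of one or two extra electrons per nucleus.
Nor do we prove a capacity bound for the Schr\"odinger operator.
\end{remark}

The arguments of~\cite{SolovejRHF,SolovejIC,FNV,Goto} compare the minimizer with Thomas-Fermi theory on a sequence of growing length scales.
We make no such comparison.
Instead we estimate the mean-field potential $\phi=V-\rho_\gamma\star|x|^{-1}$ directly, and the proof of Theorem~\ref{thm.main} has three ingredients:
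\begin{enumerate}
\item An upper bound of Sommerfeld type for $\phi$, which involves only the distance to $S$.
\item A universal lower bound $\phi\ge-C$ on all of $\R^3$ for negative ions.
\item An exterior estimate, which bounds $-\phi$ on average by a multiple of the equilibrium potential of $S_1$.
\end{enumerate}

The first ingredient is a quantum analogue of the Keller-Osserman bound~\cite{Keller,Osserman}.
We empty a ball in which $\phi$ is large and refill it with a Fermi sea.
Local comparisons of this kind also underlie the screening estimates in~\cite{OpenAI}.
The ball is chosen by a doubling argument as in~\cite{PQS}.

The second ingredient is the main new point, and it is the reason why the geometry of the nuclei does not matter.
We measure the density by a local length, in the spirit of~\cite{Shen}, and show that the density can be large only where $\phi-\inf\phi$ is large.
The proof uses nothing about the nuclei except that $V$ is superharmonic.

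For the second and third ingredients we borrow from Benguria and Lieb~\cite{BL} the idea of building a subharmonic function out of the potential and the density.
Their pointwise inequalities are not available here, because of the orbital structure and the exchange term.
We replace them by inequalities for suitable averages.

\section*{Outline}
Section~\ref{sec.local} collects the consequences of minimality and some potential theory.
Section~\ref{sec.som} contains the Sommerfeld estimate.
The density estimate of Section~\ref{sec.density} leads to the lower bound on the potential in Section~\ref{sec.lower}.
Section~\ref{sec.ext} gives the exterior estimate, and Section~\ref{sec.sep} treats widely separated nuclei.
The two theorems are deduced at the end.

\section*{Conventions}
The letters $C,c$ denote positive constants depending only on $q$.
We write $B(x,r)$ for an open ball, $\avg$ for a mean value, $d(x)=\dist(x,S)$, and $T(\gamma')=\tr(-\Delta\gamma')$.
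Throughout, $\gamma=\sum_i\lambda_i|\xi_i\rangle\langle\xi_i|$ is a minimizer for $E(N)$, and
\begin{gather*}
\rho=\rho_\gamma,\qquad\psi=\sqrt\rho,\qquad \tau=\sum_i\lambda_i|\nabla\xi_i|^2,\qquad J(x)=\int\frac{|\gamma(x,y)|^2}{|x-y|}\,dy,\\
\phi=V-\rho\star|x|^{-1},\qquad v=\phi-\inf\phi.
\end{gather*}
We use the following standard facts, which hold for every element of $\cP$.
First,
\begin{equation}
\label{hole}
|\gamma(x,y)|^2\le\rho(x)\rho(y),\qquad\int|\gamma(x,y)|^2\,dy\le\rho(x).
\end{equation}
Second, we have the Hoffmann-Ostenhof~\cite{HO} and Lieb-Thirring~\cite{LT} inequalities
\begin{equation}
\label{LT}
\tau\ge|\nabla\psi|^2,\qquad T(\gamma)\ge c\int\rho^{5/3}.
\end{equation}
Since $\rho\in L^1\cap L^{5/3}$, the function $\rho\star|x|^{-1}$ is continuous and vanishes at infinity.
Thus $\phi$ is lower semicontinuous, bounded below, and vanishes at infinity.
Outside $S$ it is continuous and satisfies $\Delta\phi=4\pi\rho$.
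By Newton's theorem,
\begin{equation}
\label{charge}
\lim_{R\to\infty}R\avg_{\partial B(0,R)}\phi=Z-N.
\end{equation}

The equilibrium potential $h_{\Sigma,t}$ of $\Sigma_t$ is the continuous function which equals $1$ on $\Sigma_t$, is harmonic elsewhere, and vanishes at infinity.
It satisfies $|x|h_{\Sigma,t}(x)\to\capa(\Sigma_t)$ as $|x|\to\infty$.
Capacity is monotone and subadditive (see~\cite{Landkof}).
Comparison with $t/|x-y|$, $y\in\Sigma$, gives
\begin{equation}
\label{cap}
h_{\Sigma,t}(x)\ge\frac{t}{\dist(x,\Sigma)}\quad(x\notin\Sigma_t),\qquad
\capa(\Sigma_{t'})\le\frac{t'}{t}\capa(\Sigma_t)\quad(t'\ge t).
\end{equation}

\section{Local estimates}
\label{sec.local}
We begin with the first-order condition for $\gamma$.
Let $\cK$ be the operator with kernel $\gamma(x,y)/|x-y|$.
It is bounded by Hardy's inequality, and it is nonnegative because $|x|^{-1}$ has a positive Fourier transform.
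Put $H=-\frac12\Delta-\phi-\alpha\cK$.

\begin{lemma}
\label{lem.EL}
There is a number $\mu\ge0$ such that
\begin{equation}
\label{EL}
\tr[(H+\mu)\gamma']\ge\tr[(H+\mu)\gamma]\quad\text{for all }\gamma'\in\cP.
\end{equation}
If $\gamma$ minimizes $\E$ over all of $\cP$, we can take $\mu=0$.
\end{lemma}

\begin{proof}
The function $E$ is non-increasing, since a widely spread state can be added far away at arbitrarily small cost.
Hence $\gamma$ minimizes $\E$ on the convex set $\{\gamma'\in\cP\colon\tr\gamma'\le N\}$.
Differentiating along segments, we get $\tr(H\gamma')\ge\tr(H\gamma)$ on this set.
The function $s\mapsto\inf\{\tr(H\gamma')\colon\gamma'\in\cP,\ \tr\gamma'\le s\}$ is finite, convex and non-increasing on $[0,\infty)$.
If $-\mu$ is a subgradient at $s=N$, then $\mu\ge0$ and \eqref{EL} holds.
For the last assertion we differentiate along arbitrary segments in $\cP$.
\end{proof}

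From now on we write
\[
u=\phi-\mu.
\]
Since $\inf\phi\le0$, we have $u\le v$.

\begin{lemma}[Localization]
\label{lem.loc}
If $0\le g\in H^1_\mathrm{loc}\cap L^\infty$ and $\int|\nabla g|^2\rho<\infty$, then
\begin{equation}
\label{loc1}
\frac12\int\left(g\tau+\psi\nabla g\cdot\nabla\psi\right)\le\int g\,(u\rho+\alpha J).
\end{equation}
If $f$ is real, bounded and Lipschitz, then
\begin{align}
\label{exch}
\int f^2J&\le\frac14T(f\gamma f)+\int f^2\rho,\\
\label{loc2}
\frac14T(f\gamma f)&\le\int(u+1)f^2\rho+\frac12\int|\nabla f|^2\rho.
\end{align}
\end{lemma}

\begin{proof}
For small $t>0$ the operator $(1-tg)\gamma(1-tg)$ belongs to $\cP$.
Inserting it into \eqref{EL} and differentiating at $t=0$ gives \eqref{loc1}.

To prove \eqref{exch}, we apply the hydrogen bound $|x-y|^{-1}\le-\frac14\Delta_x+1$ to $x\mapsto f(x)\gamma(x,y)$, integrate over $y$, and use $\lambda_i^2\le\lambda_i$.

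For $g=f^2$, the left side of \eqref{loc1} equals $\frac12T(f\gamma f)-\frac12\int|\nabla f|^2\rho$.
Thus \eqref{loc2} follows from \eqref{loc1} and \eqref{exch}.
\end{proof}

The next lemma expresses that $\phi$ is superharmonic up to the potential of the nearby electrons.

\begin{lemma}[Mean values]
\label{lem.mean}
For all $x\in\R^3$ and $r>0$,
\begin{equation}
\label{mean}
\avg_{\partial B(x,r)}\phi\le\phi(x)+\int_{B(x,r)}\left(\frac1{|x-y|}-\frac1r\right)\rho(y)\,dy,
\end{equation}
with equality if $r<d(x)$.
The integral is at most $Cr^{1/5}\|\rho\|_{L^{5/3}(B(x,r))}$.
Moreover,
\begin{equation}
\label{harnack}
r^{-6/5}\|v\|_{L^{5/2}(B(x,2r))}\le C\inf_{B(x,r)}v+Cr^{1/5}\|\rho\|_{L^{5/3}(B(x,4r))}.
\end{equation}
\end{lemma}

\begin{proof}
Newton's theorem gives \eqref{mean} and the case of equality.
The bound on the integral is H\"older's inequality, as the norm of $|y|^{-1}$ in $L^{5/2}(B(0,r))$ is $Cr^{1/5}$.

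The weak Harnack inequality \cite[Theorem 8.18]{GT} states that a nonnegative superharmonic function $w$ in $B=B(x,4r)\subset\R^3$ satisfies
\[
r^{-3/p}\|w\|_{L^p(B(x,2r))}\le C_p\inf_{B(x,r)}w,\qquad 1\le p<3.
\]
(The case of general $w$ follows from the smooth case by mollification.)
We apply it with $p=5/2$ and $w=v+(\1_B\rho)\star|x|^{-1}$.
Since $0\le w-v\le Cr^{1/5}\|\rho\|_{L^{5/3}(B)}$ in $B$, we obtain \eqref{harnack}.
\end{proof}

\section{Sommerfeld estimate}
\label{sec.som}
The aim of this section is an upper bound on the potential which does not involve the nuclear charges.

\begin{theorem}[Sommerfeld estimate]
\label{thm.som}
Let $\omega(t)=t^{-4}+t^{-4/3}$.
Then $u(x)\le C\omega(d(x))$ for all $x\notin S$.
\end{theorem}

\begin{proof}
We may assume $u(x)>0$.
Put $R=d(x)/2$, and let $y$ maximize $u(y)/\omega(R-|y-x|)$ over $B(x,R)$.
The maximum is attained, because the quotient tends to zero at the boundary.
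Set $M=u(y)>0$ and $8r=R-|y-x|$.
On the closure of $B(y,4r)$ we have $u\le M\omega(4r)/\omega(8r)\le16M$.
Since $u(x)/\omega(R)\le M/\omega(8r)$, it suffices to prove
\begin{equation}
\label{somgoal}
M\le C\omega(r).
\end{equation}
As $r^{-2}\le\omega(r)$, we may assume that $Mr^2$ exceeds a large constant.
The case of equality in \eqref{mean}, with radius $4r$, gives
\begin{equation}
\label{sommass}
\int_{B(y,2r)}\rho\le60Mr.
\end{equation}

Choose a smooth function $0\le\chi_0\le1$, radial about $y$ and supported in $B(y,r)$, with $\int\chi_0^2\ge cr^3$ and $|\nabla\chi_0|\le C/r$.
We estimate the energy of the trial state $\gamma_0=\chi_0\1(-\Delta\le M)\chi_0$ from both sides.

{\bf Upper bound.}
The density of $\gamma_0$ is $q(6\pi^2)^{-1}M^{3/2}\chi_0^2$, and $T(\gamma_0)\le(M+Cr^{-2})\tr\gamma_0$.
Since $u$ is subharmonic in $B(y,r)$ and $\chi_0$ is radial, $\int u\rho_{\gamma_0}\ge M\tr\gamma_0$.
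Using $\cK\ge0$, we find
\begin{equation}
\label{somup}
\tr[(H+\mu)\gamma_0]\le\left(-\frac M2+\frac C{r^2}\right)\tr\gamma_0\le-cM^{5/2}r^3.
\end{equation}

{\bf Lower bound.}
Take smooth $\chi,\eta\ge0$ with $\chi^2+\eta^2=1$ and $|\nabla\chi|+|\nabla\eta|\le C/r$, such that $\chi=1$ on $B(y,r)$ and $\chi=0$ outside $B(y,2r)$.
Then $\eta\gamma\eta+\gamma_0\le\eta^2+\chi_0^2\le1$, so this operator belongs to $\cP$.
By \eqref{EL} and the IMS formula,
\begin{align*}
\tr[(H+\mu)\gamma_0]&\ge\tr[(H+\mu)(\gamma-\eta\gamma\eta)]\\
&=\frac12T(\chi\gamma\chi)-\frac12\int(|\nabla\chi|^2+|\nabla\eta|^2)\rho-\int u\chi^2\rho\\
&\quad-\alpha\iint(1-\eta(z)\eta(z'))\frac{|\gamma(z,z')|^2}{|z-z'|}\,dzdz'.
\end{align*}
We have $1-\eta(z)\eta(z')\le\chi(z)^2+\chi(z')^2$.
Hence \eqref{exch} bounds the double integral by $\frac12T(\chi\gamma\chi)+2\int\chi^2\rho$.
With \eqref{sommass} and $r^{-2}\le M$, this yields
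\[
\tr[(H+\mu)\gamma_0]\ge-C(M+1)Mr.
\]

{\bf Conclusion.}
Comparison with \eqref{somup} gives $M^{3/2}r^2\le C(M+1)$.
Thus $M\le Cr^{-4}$ if $M\ge1$, and $M\le Cr^{-4/3}$ if $M\le1$.
This proves \eqref{somgoal}.
\end{proof}

\section{Density estimate}
\label{sec.density}
For $x\in\R^3$, let $\ell(x)>0$ be the unique solution of
\[
\ell(x)^{9/2}\int_{B(x,\ell(x))}\rho^{5/3}=1.
\]
The function $\ell$ is $1$-Lipschitz, because $B(y,\ell(x)-|x-y|)\subset B(x,\ell(x))$.
Since $\rho\in L^{5/3}$, it has a positive infimum and tends to infinity as $|x|\to\infty$.
By definition,
\begin{equation}
\label{ell}
\|\rho\|_{L^{5/3}(B(x,s))}\le s^{-27/10}\quad\text{for }0<s\le\ell(x).
\end{equation}
The following theorem is an averaged form of the inequality $\rho\le C(v+1)^{3/2}$.
It holds at every point, including those near the nuclei.

\begin{theorem}[Density estimate]
\label{thm.density}
For all $x\in\R^3$ we have $\ell(x)^{-3}\le C(v(x)+1)$.
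\end{theorem}

\begin{proof}
\textbf{Step 1} (Good points).
Let $\mathcal G$ be the closed set of points $y$ such that $\ell\ge\ell(y)/2$ on $B(y,8\ell(y))$.
Put $t(x,y)=\max\{\ell(y),|x-y|\}$.
We claim that
\begin{equation}
\label{good}
\text{for every $x$ there is $y\in\mathcal G$ with } t(x,y)\le16\ell(x).
\end{equation}
Indeed, let $y$ minimize $\ell(y)+|x-y|/16$.
The minimum is at most $\ell(x)$, so $t(x,y)\le16\ell(x)$.
Also $\ell(z)\ge\ell(y)-|z-y|/16$ for all $z$, so $y\in\mathcal G$.

\textbf{Step 2} (The estimate near a good point).
Let $y\in\mathcal G$ and $s=\ell(y)$.
We cover $B(y,8s)$ by a bounded number of balls of radius $s/2$ with centers in $B(y,8s)$.
Then \eqref{ell} and H\"older's inequality give
\[
\|\rho\|_{L^{5/3}(B(y,8s))}\le Cs^{-27/10},\qquad\int_{B(y,2s)}\rho\le Cs^{-3/2}.
\]
Apply \eqref{loc2} with $0\le f\le1$ such that $f=1$ on $B(y,s)$, $f=0$ outside $B(y,2s)$, and $|\nabla f|\le1/s$.
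By the Lieb-Thirring inequality, $T(f\gamma f)\ge c\int_{B(y,s)}\rho^{5/3}=cs^{-9/2}$.
Using $u\le v$, and then \eqref{harnack} with $r=2s$, we get
\begin{align*}
cs^{-9/2}&\le Cs^{-27/10}\|v\|_{L^{5/2}(B(y,2s))}+C(1+s^{-2})s^{-3/2}\\
&\le Cs^{-3/2}\left(\inf_{B(y,2s)}v+s^{-5/2}+s^{-2}+1\right).
\end{align*}
By Young's inequality, there are constants $\kappa,C_1>0$, depending only on $q$, such that
\begin{equation}
\label{near}
v\ge\kappa\ell(y)^{-3}-C_1\quad\text{on }B(y,2\ell(y)),\quad y\in\mathcal G.
\end{equation}

\textbf{Step 3} (Propagation).
Define
\[
\Theta(x,y)=\kappa\, t(x,y)^{-3}-v(x),\qquad (x,y)\in\R^3\times\mathcal G.
\]
By \eqref{good}, the theorem follows once we show $\Theta\le C$.
We may assume $\sup\Theta>C_1$.
The function $\Theta$ is upper semicontinuous.
On $\{\Theta\ge C_1\}$ the quantity $t(x,y)$ is bounded, so this set is compact.
Hence $\Theta$ attains its maximum at some $(x,y)$.
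Write $t=t(x,y)$.

By \eqref{near}, we must have $|x-y|\ge2\ell(y)$, and thus $t=|x-y|$.
Maximality in the second variable and \eqref{good} give $s\coloneqq t/16\le\ell(x)$.
For $z\in\partial B(x,s)$ we have $t(z,y)=|z-y|$, so maximality in the first variable gives
\[
v(z)-v(x)\ge\kappa\left(|z-y|^{-3}-t^{-3}\right).
\]
The mean of $|z-y|^{-3}$ over $\partial B(x,s)$ is $t^{-1}(t^2-s^2)^{-1}$.
Therefore, by Lemma~\ref{lem.mean} and \eqref{ell},
\[
\frac{\kappa}{256}\,t^{-3}\le\avg_{\partial B(x,s)}v-v(x)\le Cs^{1/5}s^{-27/10}\le Ct^{-5/2}.
\]
It follows that $t\ge c$, and so $\Theta(x,y)\le\kappa t^{-3}\le C$.
\end{proof}

\section{Lower bound on the potential}
\label{sec.lower}
We now show that the potential of a negative ion is bounded below by a universal constant.

\begin{theorem}[Lower bound]
\label{thm.lower}
If $N>Z$, then $u\ge-C$ on $\R^3$.
\end{theorem}

\begin{proof}
Put $L=\mu-\inf\phi$, so that $u=v-L$.
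We assume that $L$ exceeds a sufficiently large constant and derive a contradiction.

Let $r=\pi L^{-1/2}$.
Let $\chi$ be the positive, $L^2$-normalized first Dirichlet eigenfunction of $B(0,r)$, extended by zero.
Its eigenvalue is $L$.
The function $k=\chi^2$ belongs to $C^{1,1}(\R^3)$ and satisfies
\begin{equation}
\label{kernel}
k\le Cr^{-3},\qquad\Delta k=2|\nabla\chi|^2-2Lk.
\end{equation}
Hence $\rho_r=k\star\rho$ and $v_r=k\star v$ are $C^2$ functions, and $\Delta v_r\le4\pi\rho_r$.
We will apply the maximum principle to
\[
w=4\pi L^{-1}\rho_r-v_r.
\]

\textbf{Step 1} (Local bounds).
Let $a(x)=\inf_{B(x,r)}v$, and note that $a\le v_r$.
Suppose $a(x)\le L$.
Then $v(x')\le2L$ for some $x'\in B(x,r)$, and Theorem~\ref{thm.density} gives $\ell(x')\ge cL^{-1/3}\ge5r$.
By \eqref{ell} with center $x'$ and $s=cL^{-1/3}$,
\[
\|\rho\|_{L^{5/3}(B(x,4r))}\le CL^{9/10}.
\]
H\"older's inequality and \eqref{harnack} now show that, whenever $a(x)\le L$,
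\begin{equation}
\label{localbd}
\rho_r(x)\le CL^{9/5},\qquad
v_r(x)\le Cr^{-6/5}\|v\|_{L^{5/2}(B(x,r))}\le C\left(a(x)+L^{4/5}\right).
\end{equation}

\textbf{Step 2} (Subharmonicity).
We claim that $\Delta w\ge0$ in the open set $O=\{v_r<L^{9/10}\}$.
Let $x\in O$ and $f=\chi(\cdot-x)$, so that $\|f\psi\|_2^2=\rho_r(x)$.
By \eqref{localbd},
\[
\int_{B(x,r)}v^{5/2}\le Cr^3L^{9/4}\le CL^{3/4}.
\]
The inequalities of H\"older, Sobolev and Young, together with \eqref{LT} for $f\gamma f$, give
\begin{align*}
\int vf^2\rho&\le C\|v\|_{L^{5/2}(B(x,r))}\|\nabla(f\psi)\|_2^{6/5}\|f\psi\|_2^{4/5}\\
&\le\frac14T(f\gamma f)+CL^{3/4}\rho_r(x).
\end{align*}
By \eqref{kernel}, we have $\frac12\int|\nabla f|^2\rho=\frac14\Delta\rho_r(x)+\frac L2\rho_r(x)$.
Inserting these two relations and $u=v-L$ into \eqref{loc2}, we find
\[
\frac14\Delta\rho_r(x)\ge\left(\frac L2-1-CL^{3/4}\right)\rho_r(x)\ge\frac L4\rho_r(x).
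\]
Since $\Delta v_r\le4\pi\rho_r$, the claim follows.

\textbf{Step 3} (Maximum principle).
Consider $w$ on the closed set $G=\{v_r\le L\}$.
At infinity, $w$ tends to $\inf\phi$.
The function $k\star\phi$ is the potential of a measure of total charge $Z-N<0$.
As in \eqref{charge}, it is therefore negative at some point $x_1$.
Then $v_r(x_1)<-\inf\phi\le L$, so $x_1\in G$ and $w(x_1)>\inf\phi$.
Consequently, the set $\mathcal M$ of maximum points of $w$ on $G$ is nonempty and compact.

Since $\inf v=0$, there is a point $x_0$ with $a(x_0)\le1$.
By \eqref{localbd}, $v_r(x_0)\le CL^{4/5}$, and in particular $x_0\in G$.
For $x\in\mathcal M$ we have $w(x)\ge w(x_0)\ge-v_r(x_0)$.
Using \eqref{localbd} once more, we get
\[
v_r(x)\le4\pi L^{-1}\rho_r(x)+v_r(x_0)\le CL^{4/5}<L^{9/10}.
\]
Thus $\mathcal M\subset O\subset G$.
By Step 2 and the strong maximum principle, $\mathcal M$ is open.
A nonempty subset of $\R^3$ cannot be both compact and open, so we have a contradiction.
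\end{proof}

\section{Exterior estimate}
\label{sec.ext}
Let $h=h_{S,1}$ be the equilibrium potential of $S_1$.
For $d(x)>3/2$ we put
\[
r(x)=\frac{d(x)}{10},\qquad\overline F(x)=\avg_{B(x,r(x))}F
\]
for a continuous function $F$ on $\{d>1\}$.
The purpose of this averaging is to absorb the exchange term.

\begin{theorem}[Exterior estimate]
\label{thm.ext}
If $N>Z$, then $-\overline\phi\le Ch$ on $\{d>2\}$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm.som}, there is a constant $C_2>0$ with $u\le C_2$ on $\{d=1\}$.
In $\{d>1\}$ the function $u$ is subharmonic, and it tends to $-\mu\le0$ at infinity.
Thus $u\le C_2h$ there.
Together with Theorem~\ref{thm.lower}, this shows that $U=C_2h-u$ satisfies
\begin{equation}
\label{U}
0\le U\le C,\qquad-\Delta U=4\pi\rho,\qquad-\phi\le U\qquad\text{in }\{d>1\}.
\end{equation}
Let $P_s$ be the potential of a unit charge spread uniformly over $B(0,s)$.
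Explicitly, $P_s(y)=(3s^2-|y|^2)/(2s^3)$ for $|y|\le s$, and $P_s(y)=|y|^{-1}$ otherwise.
Put $\Gamma_s=|y|^{-1}-P_s\ge0$.
If $B(x,s)\subset\{d>1\}$, Newton's theorem gives
\begin{equation}
\label{ballmean}
U(x)-\avg_{B(x,s)}U=\Gamma_s\star\rho(x).
\end{equation}

\textbf{Step 1} (An inequality for $\psi$).
Let $d(x)>3/2$ and $r=r(x)$.
In the definition of $J(x)$ we use $|x-y|^{-1}\le\Gamma_r(x-y)+3/(2r)$.
By \eqref{hole}, \eqref{ballmean} and \eqref{cap},
\[
J(x)\le\left(\Gamma_r\star\rho(x)+\frac{15}{d(x)}\right)\rho(x)\le\left(U(x)-\overline U(x)+15h(x)\right)\rho(x).
\]
With $C_3=C_2+15$, it follows that $u\rho+\alpha J\le(C_3h-\overline U)\rho$ almost everywhere in $\{d>3/2\}$.

Let $0\le\zeta\in C_c^\infty(\{d>3/2\})$ and $\epsilon>0$.
The function $g=\zeta/(\psi+\epsilon)$ is admissible in \eqref{loc1}.
Since $\tau\ge|\nabla\psi|^2$, we have $g\tau+\psi\nabla g\cdot\nabla\psi\ge\psi(\psi+\epsilon)^{-1}\nabla\zeta\cdot\nabla\psi$.
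Letting $\epsilon\to0$, we obtain
\begin{equation}
\label{psi}
\Delta\psi\ge2\left(\overline U-C_3h\right)\psi\quad\text{in }\{d>3/2\}
\end{equation}
in the sense of distributions.

\textbf{Step 2} (Pointwise bounds).
Let $\Lambda=64C_3$ and $\mathcal F=\{d\ge2,\ \overline U\ge\Lambda h\}$.
Fix $x\in\mathcal F$ and put $r=r(x)$.
For $y\in B(x,r/2)$ we have $d(y)>3/2$, $r(y)\le2r$, and $B(y,2r)\subset\{d>1\}$.
Since $U\ge0$ is superharmonic and $h\ge0$ is harmonic,
\[
\overline U(y)\ge\avg_{B(y,2r)}U\ge\frac18\overline U(x),\qquad
h(y)=\avg_{B(y,r)}h\le8\avg_{B(x,2r)}h=8h(x).
\]
Thus $\overline U\ge C_3h$ on $B(x,r/2)$, and $\psi$ is subharmonic there by \eqref{psi}.
In a neighborhood of $\mathcal F$ we use the upper semicontinuous representative of $\psi$.

The function $\Gamma_{2r}-\Gamma_r=P_r-P_{2r}$ is nonnegative, and it is at least $1/(4r)$ on $B(0,r)$.
Subtracting \eqref{ballmean} for $s=r$ from \eqref{ballmean} for $s=2r$, and using $U\ge0$, we get
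\[
\int_{B(x,r)}\rho\le4r\,\overline U(x).
\]
The mean value inequality for $\psi$ then gives $\psi^2\le Cr^{-2}\overline U(x)$ on $B(x,r/4)$.
We split the integral below at $|x-y|=r/4$ and find
\[
U(x)-\overline U(x)\le\int_{B(x,r)}\frac{\rho(y)}{|x-y|}\,dy\le C\overline U(x).
\]
Finally, $1/d\le h\le h^{1/2}\le\overline U{}^{1/2}$ on $\mathcal F$.
Altogether, there is a constant $C_4$ such that
\begin{equation}
\label{pointwise}
U\le C\overline U,\qquad\psi\le C\,\overline U{}^{1/2}d^{-1}\le C_4\overline U\qquad\text{on }\mathcal F.
\end{equation}

\textbf{Step 3} (Maximum principle).
The open set $\Omega=\{d>2,\ \overline U>\Lambda h\}$ has its closure in $\mathcal F$.
By \eqref{psi} and \eqref{pointwise}, we have $\Delta\psi\ge\overline U\psi\ge\rho/C_4$ in $\Omega$.
Hence
\[
w=-\phi+4\pi C_4\psi
\]
is subharmonic in $\Omega$ and upper semicontinuous on its closure.

At a point of $\partial\Omega$, either $\overline U=\Lambda h$, or $d=2$ and so $h\ge1/2$.
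In both cases $\overline U\le Ch$, by \eqref{U}.
Then \eqref{U} and \eqref{pointwise} give $w\le Ch$ on $\partial\Omega$.
They also show that $w\to0$ as $|x|\to\infty$ in $\Omega$.
By the maximum principle, $w\le Ch$ in $\Omega$.

Since $\phi$ is subharmonic outside $S$, we conclude that $-\overline\phi\le-\phi\le w\le Ch$ in $\Omega$.
In the rest of $\{d>2\}$ we have $-\overline\phi\le\overline U\le\Lambda h$.
\end{proof}

\section{Separated nuclei}
\label{sec.sep}
This section prepares the proof of Theorem~\ref{thm.sharp}.
We put $z=1/2$ and show that, if nuclei of charge $z$ are far enough apart, the potential is negative on a sphere around each of them.

\begin{theorem}[Negative potential]
\label{thm.sep}
There are constants $r\ge1$ and $c>0$, depending only on $q$, with the following property.
Let $m=z\sum_{j=1}^K\delta_{R_j}$ with $|R_i-R_j|\ge16r$ for $i\ne j$, and assume that $\gamma$ minimizes $\E$ over all of $\cP$.
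Then $\phi\le-c$ on $\partial B(R_j,6r)$ for every $j$.
\end{theorem}

We first recall why a single such nucleus binds more than $z$ electrons; the argument goes back to~\cite{BBL}.
Let $\Eat$ be the functional for $m=z\delta_0$, and put
\[
e(n)=\inf\{\Eat(\gamma')\colon\gamma'\in\cP,\ \tr\gamma'\le n\}.
\]

\begin{lemma}
\label{lem.atom}
There are $\sigma\in(0,1/2)$ and $\gamma_0\in\cP$, with compactly supported density and $\tr\gamma_0\le1$, such that $\Eat(\gamma_0)<e(z+\sigma)$.
\end{lemma}

\begin{proof}
For $n\le1$ we have
\[
e(n)=\inf_{f\ge0,\ \|f\|_2^2\le n}\left\{\frac12\int|\nabla f|^2-z\int\frac{f^2}{|x|}+(1-\alpha)D[f^2]\right\}.
\]
Indeed, \eqref{hole} and \eqref{LT} give the inequality $\ge$, and states of rank one give equality.
The expression in braces is convex in $f^2$.
Thus $e$ is convex on $[0,1]$, and hence continuous on $(0,1)$.
By approximation, it is enough to prove $e(1)<e(z)$.

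By weak lower semicontinuity, the infimum $e(z)<0$ is attained at some $f\neq0$.
Averaging $f^2$ over rotations, we may take $f$ radial.
If $e(1)=e(z)$, then $f$ is a minimizer for $e(1)$ at which the constraint is not active.
Newton's theorem then gives
\[
-\frac12\Delta f=\left(\frac z{|x|}-(1-\alpha)f^2\star|x|^{-1}\right)f\ge0.
\]
A nonzero, nonnegative superharmonic function on $\R^3$ is bounded below by a positive multiple of $|x|^{-1}$ for large $|x|$.
This contradicts $f\in L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.sep}]
We fix $\sigma$ and $\gamma_0$ as in Lemma~\ref{lem.atom} and take $r$ large.
In particular, $\rho_{\gamma_0}$ is supported in $B(0,r/2)$.
Until $r$ is fixed in Step 3, all constants are independent of $r$.
We may assume $R_j=0$.
Since we can take $\mu=0$, Theorem~\ref{thm.som} gives a constant $C_5$ with
\begin{equation}
\label{annulus}
\phi(x)\le C_5r^{-4/3}\quad\text{for }4r\le|x|\le8r.
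\end{equation}
Let $p(s)$ be the mean of $\phi$ over $\partial B(0,s)$, and let $n(s)=\int_{B(0,s)}\rho$.
We claim that
\begin{equation}
\label{negmean}
p(4r)<-\frac{\sigma}{16r}.
\end{equation}
In Steps 1 and 2 we assume the opposite and reach a contradiction.

\textbf{Step 1} (The field of the other charges).
Newton's theorem gives $p'(s)=(n(s)-z)/s^2$ for $0<s\le8r$.
Hence
\[
\frac{n(4r)-z}{8r}\le p(8r)-p(4r)\le C_5r^{-4/3}+\frac\sigma{16r},
\]
and so $n(4r)\le z+\sigma<1$ for large $r$.
Let $B=B(0,4r)$ and
\[
W=\phi-\frac z{|x|}+(\1_B\rho)\star|x|^{-1}.
\]
This function is harmonic in $B$ and continuous up to the boundary.
By \eqref{annulus} and Newton's theorem, the mean of its positive part over $\partial B$ is at most $C/r$.
By our assumption on $p(4r)$, the mean of $W$ over $\partial B$ is at least $-C/r$.
Thus the mean of $|W|$ is at most $C/r$, and Poisson's formula gives $|W|\le C/r$ on $B(0,2r)$.

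\textbf{Step 2} (Replacing the atom).
Let $\chi,\eta$ be as in the proof of Theorem~\ref{thm.som}, with center $0$, and put
\[
\Phi=V-\frac z{|x|}-(\eta^2\rho)\star|x|^{-1}=W-(\1_B\eta^2\rho)\star|x|^{-1}.
\]
The IMS formula gives
\begin{align*}
\E(\gamma)&=\E(\eta\gamma\eta)+\Eat(\chi\gamma\chi)-\int\Phi\chi^2\rho-\frac12\int(|\nabla\chi|^2+|\nabla\eta|^2)\rho\\
&\quad-\alpha\iint\chi(x)^2\eta(y)^2\frac{|\gamma(x,y)|^2}{|x-y|}\,dxdy.
\end{align*}
By \eqref{hole}, the part of the double integral with $y\in B$ is at most $\int(W-\Phi)\chi^2\rho$.
The part with $y\notin B$ is at most $(2r)^{-1}\int\chi^2\rho$.
Since $\tr(\chi\gamma\chi)\le z+\sigma$, we obtain
\[
\E(\gamma)\ge\E(\eta\gamma\eta)+e(z+\sigma)-\frac Cr.
\]
On the other hand, $\eta\gamma\eta$ and $\gamma_0$ have disjoint supports, and $\Phi\ge-C/r$ on $B(0,r/2)$.
Minimality of $\gamma$ over $\cP$ gives
\begin{align*}
\E(\gamma)\le\E(\eta\gamma\eta+\gamma_0)&=\E(\eta\gamma\eta)+\Eat(\gamma_0)-\int\Phi\rho_{\gamma_0}\\
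&\le\E(\eta\gamma\eta)+\Eat(\gamma_0)+\frac Cr.
\end{align*}
For large $r$ these two bounds contradict Lemma~\ref{lem.atom}.
This proves \eqref{negmean}.

\textbf{Step 3} (From the mean to a pointwise bound).
By \eqref{annulus}, the function $A=C_5r^{-4/3}-\phi$ is nonnegative and superharmonic in $\{4r<|x|<8r\}$.
Let $A_0$ be the harmonic function in this annulus which equals $A$ on the inner sphere and $0$ on the outer one.
Then $0\le A_0\le A$.
The mean of $A_0$ over $\{|x|=6r\}$ is one third of its mean over the inner sphere, so it is at least $\sigma/(48r)$ by \eqref{negmean}.
Harnack's inequality gives $A_0\ge c/r$ on $\{|x|=6r\}$.
On this sphere we therefore have $\phi\le C_5r^{-4/3}-c/r$.
Fixing $r$ large enough completes the proof.
\end{proof}

\section*{Proof of Theorem~\ref{thm.main}}
We may assume $N>Z$.
With $P_s$ as in Section~\ref{sec.ext},
\[
|x|\,\overline\phi(x)=\int|x|\,P_{r(x)}(x-y)\,d(m-\rho)(y).
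\]
For large $|x|$ the integrand is bounded by $15|x|/d(x)\le30$, and it tends to $1$ for each fixed $y$.
Dominated convergence and Theorem~\ref{thm.ext} give
\[
N-Z=-\lim_{|x|\to\infty}|x|\,\overline\phi(x)\le C\lim_{|x|\to\infty}|x|\,h(x)=C\capa(S_1).
\]
For $K$ point nuclei, $S_1$ is a union of $K$ unit balls, and it lies in a ball of radius $1+\diam S$.
Hence $\capa(S_1)\le\min\{K,1+\diam S\}$.\qed

\section*{Proof of Theorem~\ref{thm.sharp}}
Let $r$ be as in Theorem~\ref{thm.sep}.
Choose a maximal subset $S=\{R_1,\dots,R_K\}$ of $\Sigma$ whose points have mutual distances at least $16r$, and let $m=\frac12\sum_j\delta_{R_j}$.
By maximality, $\Sigma_1\subset S_{18r}$.
Thus \eqref{cap} gives $\capa(\Sigma_1)\le3\capa(S_{6r})$.

For each $n>0$, the functional $\E$ has a minimizer on $\{\gamma'\in\cP\colon\tr\gamma'\le n\}$.
This is standard (cf.~\cite{LiebSimon,SolovejRHF}).
A minimizing sequence has bounded kinetic energy because $X\le D$.
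Along a subsequence it converges weakly, its densities and kernels converge almost everywhere, and the attraction converges.
The trace and the kinetic energy are weakly lower semicontinuous, and Fatou's lemma applies to $D-\alpha X$ by \eqref{hole}.

By Theorem~\ref{thm.main}, all these minimizers have trace at most $N_*=Z+C\capa(S_1)$.
Hence a minimizer $\gamma$ for $n=N_*$ minimizes $\E$ over all of $\cP$.
It is nonzero, since $\inf\E<0$.

If $\alpha=1$, we can take $\gamma$ to be a projection.
Indeed, $D=X$ on states of rank one, so $\E$ is affine in each eigenvalue $\lambda_i$ separately.
By minimality, any $\lambda_i\in(0,1)$ can be raised to $1$ without changing the energy.
The trace always remains at most $N_*$, so this process stops after finitely many steps.

Let $N=\tr\gamma$, so that $\gamma$ is a minimizer for $E(N)$.
By Theorem~\ref{thm.sep}, $\phi\le-c$ on $\partial S_{6r}$.
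Outside $S_{6r}$ the function $\phi$ is subharmonic and vanishes at infinity, and so $\phi\le-c\,h_{S,6r}$ there.
From \eqref{charge} we conclude that
\[
N-Z\ge c\capa(S_{6r})\ge\frac c3\capa(\Sigma_1).
\]
This is the desired bound.\qed

\end{document}
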